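\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand\R{{\mathbf R}}
\newcommand\Hyp{{\mathbf H}}
\newcommand\B{{\mathcal B}}
\newcommand\F{{\mathcal F}}
\newcommand\Sph{{\mathcal S}}
\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[Limiting absorption on hyperbolic manifolds]{Limiting absorption and spectral gaps for hyperbolic manifolds of every dimension, and applications}
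\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At high energy, the constant in the limiting absorption principle is governed by the trapped geodesics. When these are all unstable one expects only a logarithmic loss, and a strip free of resonances, however large the trapped set is. We prove this for every convex cocompact hyperbolic manifold, in every dimension. For surfaces this is a theorem of Bourgain and Dyatlov. In higher dimensions the limit set may contain circles, which puts it outside the scope of the fractal uncertainty principle of Cohen. We prove an uncertainty principle that needs holes along lines only at a small proportion of scales. We then use Ratner's theorem to confine the remaining scales to a locally finite family of spheres, and obtain a power saving from the curvature of those spheres. As applications, we give a limiting absorption principle at all energies on asymptotically conic manifolds with a hyperbolic core, and we show that on a compact hyperbolic manifold of any dimension every semiclassical measure has full support.
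\end{abstract}

\maketitle

\section{Introduction}

\subsection{The limiting absorption principle for hyperbolic space}

Let $d\ge1$. The Laplacian on $\Hyp^{d+1}$ has spectrum $[d^2/4,\infty)$, and the resolvent
$$R_0(\la):=(-\Delta-d^2/4-\la^2)^{-1}$$
is bounded on $L^2$ for $\Im\la>0$. Its norm blows up as $\la$ approaches the real axis. After localisation in space, however, it has a limit there and continues beyond.

\begin{proposition}[Limiting absorption for $\Hyp^{d+1}$]
Let $\chi\in C_c^\infty(\Hyp^{d+1})$ and $\gamma>0$. Then $\chi R_0(\la)\chi$ continues meromorphically to the complex plane, and for some $C$,
\begin{equation}\label{free}
\|\chi R_0(\la)\chi\|_{L^2\to L^2}\le C|\la|^{-1}\qquad\hbox{when } |\Re\la|\ge C,\ |\Im\la|\le\gamma.
\end{equation}
\end{proposition}

This is classical (see \cite[Chapter 5]{DZw}), and reflects the fact that all geodesics escape. On a general asymptotically conic manifold, Rodnianski and Tao \cite{RT} proved limiting absorption estimates at all energies. At high energy these have the form \eqref{free}, for real $\la$, if there is no trapping. In general they lose a factor $e^{C|\la|}$, as in \cite{B98}, \cite{CV}, and stable trapping shows that this loss can occur. The intermediate regimes are left aside in \cite{RT}. The principal one is hyperbolic trapping. If the trapped set is thin, in the sense of a pressure condition, the loss is only logarithmic \cite{NZ}, \cite{Da}. Zworski \cite[Conjecture 3]{Zw} conjectured that a resonance-free strip exists without any such condition. We prove this in its basic model case.

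\subsection{Convex cocompact manifolds}

\begin{definition}
Let $M=\Gamma\backslash\Hyp^{d+1}$ be a hyperbolic manifold with non-empty limit set $\Lambda\subset\partial\Hyp^{d+1}$. Its \emph{convex core} is the quotient by $\Gamma$ of the convex hull of $\Lambda$. We call $M$ \emph{convex cocompact} if $M$ is not compact but its convex core is.
\end{definition}

On such a manifold $R(\la):=(-\Delta_M-d^2/4-\la^2)^{-1}$ continues meromorphically as a map $L^2_{\rm comp}\to L^2_{\rm loc}$ (see \cite[Chapter 5]{DZw}). Its poles are the \emph{resonances}.

\begin{theorem}[Spectral gap and limiting absorption]\label{main}
Let $M$ be a convex cocompact hyperbolic manifold of dimension $d+1\ge2$. Then there is $\beta>0$ with the following properties.
\begin{itemize}
\item (Spectral gap) Only finitely many resonances have $\Im\la\ge-\beta$. For every $\chi\in C_c^\infty(M)$ and $\eps>0$ there is $C$ such that
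\begin{equation}\label{strip}
\|\chi R(\la)\chi\|_{L^2\to L^2}\le C|\la|^{-1+2\max(0,-\Im\la)+\eps}
\end{equation}
when $|\Re\la|\ge C$ and $-\beta\le\Im\la\le1$.
\item (Limiting absorption) For real $\la$ with $|\la|\ge C$,
\begin{equation}\label{lap}
\|\chi R(\la)\chi\|_{L^2\to L^2}\le C|\la|^{-1}\log|\la|.
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
Let $\delta$ be the dimension of $\Lambda$. For $\delta<d/2$ the gap comes from Patterson--Sullivan theory \cite{Pa}, \cite{Su}; for improvements see \cite{Na}, \cite{St}, \cite{DZa}, \cite{BLT}. Dyatlov and Zahl \cite{DZa} reduced the general problem to a fractal uncertainty principle for $\Lambda$, and Bourgain and Dyatlov \cite{BD} proved that principle when $d=1$. Their theorem was extended to planar obstacles in \cite{Va} and to negatively curved surfaces in \cite{Ta}.
\end{remark}

\begin{remark}
For $d\ge2$, following work of Han and Schlag \cite{HS}, Cohen \cite{Co} proved an uncertainty principle for sets that are porous along lines. Such a set cannot contain a circle. Thus this result does not apply when $M$ contains a closed totally geodesic surface, as does every three-manifold whose convex core has totally geodesic boundary. The recent gap theorem of Cunningham \cite{Cu} for complex hyperbolic manifolds likewise excludes complex circles. Theorem \ref{main} makes no assumption on $\Lambda$.
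\end{remark}

\begin{remark}
The logarithm in \eqref{lap} matches the loss which, in Euclidean scattering, any trapping is known to force \cite{BBR}. Our value of $\beta$ is ineffective in the sense of \cite{RT}, because of the compactness arguments in Section \ref{unip-sec}. We do not treat variable curvature on the trapped set.
\end{remark}

\subsection{An uncertainty principle}

Theorem \ref{main} follows from an estimate which also makes sense for compact $M$. Identify $\Hyp^{d+1}$ with the half-space $\R^d\times(0,\infty)$. For $x\in\R^d$ and an integer $t$, let $v(x,t)\in SM$ be the projection to $M$ of the downward unit vector at $(x,2^{-t})$. For $K\subset SM$ put
$$Z_K(T,\alpha):=\{x\in\R^d:\ v(x,t)\notin K\hbox{ for at most $\alpha T$ integers } t\in[0,T]\}.$$
For $\chi\in C_c^\infty(\{(x,y)\in\R^d\times\R^d:x\ne y\})$ put
$$\B_{\la,\chi}f(x):=\la^{d/2}\int_{\R^d}|x-y|^{2i\la}\chi(x,y)f(y)\,dy.$$

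\begin{theorem}[Uncertainty principle]\label{fup}
Let $M$ be a compact or convex cocompact hyperbolic manifold, and let $K_1,K_2$ be compact proper subsets of $SM$. There are $\alpha,\beta>0$, depending only on $M,K_1,K_2$, such that for any choice of half-space coordinates and any $\chi$,
$$\|1_{Z_{K_1}(T,\alpha)}\B_{\la,\chi}1_{Z_{K_2}(T,\alpha)}\|_{L^2\to L^2}\le C\la^{-\beta}$$
for all integers $T\ge1$ and all $2^T\le\la<2^{T+1}$, with $C$ independent of $T$ and $\la$.
\end{theorem}

We prove Theorems \ref{main} and \ref{fup} in Section \ref{main-sec}.

\begin{remark}
For the Fourier transform in $\R^2$, two orthogonal lines violate the uncertainty principle although both are porous; see \cite[Section 6]{Dy}. This configuration can occur in our sets over arbitrarily long ranges of scales. The point of the proof is that such a line is a piece of a sphere, whose curvature is visible at the scale where the line first appears.
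\end{remark}

\subsection{Applications}

We first return to the setting of \cite{RT}. Call a complete connected manifold $M'$ \emph{asymptotically conic} if outside a compact set its metric is $dr^2+r^2k(1/r)$, where $k(s)$ is a family of metrics on a closed manifold, smooth up to $s=0$. Extend $r$ to a positive smooth function on $M'$.

\begin{proposition}[Conic manifolds with a hyperbolic core]\label{conic}
Let $M'$ be asymptotically conic, of dimension at least three. Suppose that an open subset of $M'$ is isometric to a neighbourhood of the convex core of a convex cocompact hyperbolic manifold, and that every geodesic of $M'$ which is bounded in both time directions lies in this core. Then for all $s>1/2$ and $\la>0$,
\begin{equation}\label{conic-lap}
\|r^{-s}(-\Delta_{M'}-\la^2\mp i0)^{-1}r^{-s}\|_{L^2\to L^2}\le C_s\la^{-1}\log(2+\la).
\end{equation}
With $m(\la):=(\la/\log(2+\la))^{1/2}$, one has the global-in-time smoothing estimate
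$$\int_\R\|r^{-s}m(\sqrt{-\Delta_{M'}})e^{it\Delta_{M'}}f\|_{L^2}^2\,dt\le C_s\|f\|_{L^2}^2.$$
\end{proposition}

Manifolds of this kind were studied in \cite{BGH} under the condition $\delta<d/2$. Our second application concerns closed manifolds.

\begin{theorem}[Control of eigenfunctions]\label{control}
Let $M$ be a compact connected hyperbolic manifold of any dimension, and let $a\in C_c^\infty(T^*M)$ not vanish identically on $S^*M$. Then for all small $h>0$ and all $u\in H^2(M)$,
$$\|u\|_{L^2}\le C\|\Op_h(a)u\|_{L^2}+C\frac{\log(1/h)}h\|(-h^2\Delta_M-1)u\|_{L^2}.$$
In particular, every semiclassical measure of eigenfunctions has support equal to $S^*M$. For each non-empty open $\Omega\subset M$ there is $c_\Omega>0$ with $\|u\|_{L^2(\Omega)}\ge c_\Omega\|u\|_{L^2(M)}$ for all eigenfunctions $u$.
\end{theorem}

\begin{remark}
For surfaces this is due to Dyatlov and Jin \cite{DJ}, and in variable curvature to Dyatlov, Jin and Nonnenmacher \cite{DJN}. In higher dimensions Kim and Miller \cite{KM} combined Cohen's theorem with Ratner's theory to show that the support contains the cosphere bundle of a compact totally geodesic submanifold; see \cite{ADM} for the complex hyperbolic case. Theorem \ref{control} rules out measures carried entirely by such submanifolds.
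\end{remark}

Both applications are proved in Section \ref{app-sec}.

\section{Key estimates}\label{key-sec}

Unmarked norms are $L^2$ norms or operator norms on $L^2$. We write $E(r)$ for the closed $r$-neighbourhood of $E$, and $E_t$ for the union of the half-open dyadic cubes of side $2^{-t}$ that meet $E$. The operator $\F$ has kernel $(2\pi)^{-d/2}e^{ix\cdot\xi}$. A \emph{sphere} is a round sphere or an affine subspace of $\R^d$, of dimension between $1$ and $d-1$. An affine subspace has radius $\rad\Sigma=\infty$.

Fix dyadic unit cubes $Q,Q'$ with $10\le\dist(Q,Q')\le100d$, and let $2^T\le\la<2^{T+1}$. Put $\Phi(x,y):=\log|x-y|^2$, and let $\B:L^2(Q')\to L^2(Q)$ have kernel $\la^{d/2}e^{i\la\Phi}$. A \emph{window} is an interval $[a,b]\subset[0,T]$ with integer endpoints. For $X\subset Q$ and $Y\subset Q'$ define
\begin{equation}\label{Ndef}
N_{a,b}(X,Y):=\sup_{I,J}\|1_{X_b\cap I}\,\B\,1_{Y_{T-a}\cap J}\|,
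\end{equation}
where $I\subset Q$ and $J\subset Q'$ are dyadic cubes of sides $2^{-a}$ and $2^{b-T}$. Thus $N_{a,b}$ sees $X$ at the times in $[a,b]$, and $Y$ at the times in $[T-b,T-a]$. It is subadditive in each set. Exchanging $x$ and $y$ replaces $[a,b]$ by $[T-b,T-a]$.

Our first estimate says that gains from different windows multiply.

\begin{lemma}[Induction on scales]\label{scales}
There is $C_0=C_0(d)$ such that for any windows $[a_1,b_1],\dots,[a_m,b_m]$ with disjoint interiors,
$$N_{0,T}(X,Y)\le C_0^{m+1}\prod_{i=1}^mN_{a_i,b_i}(X,Y).$$
\end{lemma}

Within one window, $\B$ is essentially a Fourier transform.

\begin{lemma}[Linearisation]\label{linear}
Suppose $b-a\le T-b$. Let $I,J$ be as in \eqref{Ndef}, let $\dist(y_0,J)\le2^{b-T}$, and let $\kappa(x):=2(y_0-x)/|y_0-x|^2$. There is $C_1=C_1(d)$ such that for measurable $E\subset I$ and $E'\subset J$,
$$\|1_E\B1_{E'}\|\le C_1\|1_{\kappa(E)}\F1_{\la E'}\|.$$
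\end{lemma}

These two lemmas are proved in Section \ref{scales-sec}. Note that $\kappa$ maps spheres to spheres, and is bi-Lipschitz on $Q(3)$ with constants depending only on $d$.

\begin{definition}
A set $Y\subset\R^d$ is \emph{radially $\nu$-porous at $\xi$ at scale $r$} if for every unit vector $e$ there is $s\in[-r,r]$ such that the ball $B(\xi+se,\nu r)$ misses $Y$.
\end{definition}

\begin{proposition}[Uncertainty from sparse scales]\label{sparse}
Let $\nu,\theta,\eta\in(0,1)$, and let $W$ be a sufficiently large integer, depending on $d,\nu,\theta,\eta$. Let $X,Y\subset\R^d$ be measurable, and suppose that
\begin{itemize}
\item every ball of radius $r\in[2^{-W},1]$ contains a ball of radius $\nu r$ that misses $X$;
\item for every $\xi\in Y$ there are at least $\theta W$ integers $j\in[0,W]$ such that $Y$ is radially $\nu$-porous at $\xi$ at scale $2^j$.
\end{itemize}
Then $\|1_X\F1_Y\|\le\eta$.
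\end{proposition}

We prove this in Section \ref{uc-sec}. In contrast with \cite{Co}, the porous scales may be sparse and may depend on the point. We need this because a typical geodesic makes long excursions near totally geodesic submanifolds, when there are any. The next result, proved in Section \ref{unip-sec}, says that such excursions are the only obstruction to porosity.

\begin{proposition}[Holes or spheres]\label{holes}
Let $M$ be as in Theorem \ref{fup}, and let $K$ be a compact proper subset of $SM$. There is a family $\Sph$ of spheres in $\partial\Hyp^{d+1}$, possibly empty, with the following properties in all half-space coordinates. The constants do not depend on the coordinates.
\begin{enumerate}
\item There is $n_0\ge1$ such that for all $x\in\R^d$ and $r>0$,
\begin{equation}\label{locfin}
\#\{\Sigma\in\Sph:\ \dist(x,\Sigma)\le r\le\rad\Sigma\}\le n_0.
\end{equation}
\item For every $L$ there are $\nu,t_1>0$ such that the following holds whenever $v(x,t)\in K$. Call a ball of radius $\nu2^{-t}$ a \emph{hole} if each of its points $z$ has $v(z,t')\notin K$ for some integer $t'\in[t,t+t_1]$. Then $B(x,2^{-t})$ contains a hole. If moreover no $\Sigma\in\Sph$ obeys
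\begin{equation}\label{near}
\dist(x,\Sigma)\le2^{-t-L},\qquad\rad\Sigma\ge2^{-t+L},
\end{equation}
then for every unit vector $e$ there is a hole with centre $x+se$, $|s|\le2^{-t}$.
\end{enumerate}
\end{proposition}

\begin{definition}
The \emph{visit} of $x$ to $\Sigma\in\Sph$ is the convex hull of the set of integers $t\in[0,T]$ with $\dist(x,\Sigma)\le2^{-t}\le\rad\Sigma$. We call $x$ \emph{$L$-spherical} if its visits of length at least $L$ cover $[0,T]$ up to a set of measure at most $T/1000$.
\end{definition}

\begin{proposition}[Uncertainty from curvature]\label{curv}
Let $\Sph$ be any family of spheres obeying \eqref{locfin}. There are an integer $L$ and a constant $C$, depending only on $d$ and $n_0$, such that
$$N_{0,T}(X,Y)\le C2^{-T/20000}$$
whenever $X\subset Q$ and $Y\subset Q'$ consist of $L$-spherical points.
\end{proposition}

This is proved in Section \ref{curv-sec}.

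\section{Proof of main theorem}\label{main-sec}

\subsection{Proof of Theorem \ref{fup}}

We may assume that $T$ is large. By a Whitney decomposition, $\supp\chi$ is covered by finitely many disjoint products of dyadic cubes, each of which becomes a product $Q\times Q'$ as in Section \ref{key-sec} after dilation by a power of two. The dilation is a change of half-space coordinates which shifts time by a bounded amount. We can remove $\chi$ by expanding it in a Fourier series. So it suffices to prove
\begin{equation}\label{goal}
N_{0,T}(X,Y)\le C2^{-\beta T}\quad\hbox{for } X\subset Q\cap Z_{K_1}(T,2\alpha),\quad Y\subset Q'\cap Z_{K_2}(T,2\alpha).
\end{equation}

Let $\Sph$ be the union of the families given by Proposition \ref{holes} for $K_1$ and $K_2$. Take $L$ from Proposition \ref{curv}, and then take $\nu,t_1$ from Proposition \ref{holes}, valid for both sets. By Proposition \ref{curv}, subadditivity and symmetry, we may assume that no point of $Y$ is $L$-spherical.

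Put $\theta:=1/1000$. Call an integer $t\in[0,T)$ \emph{free} for $y$ if $[t,t+1]$ lies in no visit of $y$ of length at least $L$. Each $y\in Y$ has more than $\theta T$ free times. At a free time, no sphere obeys \eqref{near} at $y$.

Choose $\eta=\eta(d)$ so small that $4C_0(C_1\eta)^{\theta/4}\le1/2$. Let $W\ge t_1$ be a large integer, depending on $d,\nu,t_1$, and put $\alpha:=\theta/(100W)$. We use the windows $[a,b]=[iW,(i+1)W]$ contained in $[W,T-W]$. Such a window is
\begin{itemize}
\item \emph{good for $x\in X$} if $v(x,t)\in K_1$ for all integers $t\in[a,b+t_1]$;
\item \emph{good for $y\in Y$} if $v(y,t)\in K_2$ for all integers $t\in[T-b,T-a+t_1]$, and $y$ has at least $\theta W/2$ free times in $[T-b,T-a)$.
\end{itemize}
For each $y$, the condition on free times holds in at least $\theta T/(2W)-3$ windows. Each time spent outside $K_1$ or $K_2$ spoils at most three windows. Hence for any $x\in X$ and $y\in Y$, the number of windows good for both is at least
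$$\frac{\theta T}{2W}-3-12\alpha T\ge\frac{\theta T}{4W}.$$
Partition $X$ and $Y$ according to their sets of good windows. This gives at most $4^{T/W}$ pairs of pieces $X',Y'$.

Fix such a pair, and a window good for both pieces. By Lemma \ref{linear} and a dilation, each norm in the definition of $N_{a,b}(X',Y')$ is at most $C_1\|1_{\tilde X}\F1_{\tilde Y}\|$, where
$$\tilde X:=2^a\kappa(X'_b\cap I),\qquad\tilde Y:=2^{-a}\la(Y'_{T-a}\cap J).$$
The holes given by Proposition \ref{holes} at points of $X'$ and times in $[a,b]$ miss $X'$. Passing to $X'_b$ destroys them only at the $O_\nu(1)$ finest scales. Thus $\tilde X$ obeys the first hypothesis of Proposition \ref{sparse}, with $c(d)\nu$ in place of $\nu$ and $W-O_\nu(1)$ in place of $W$.

In the same way, a free time $t\in[T-b,T-a)$ of $y\in Y'$ makes $\tilde Y$ radially $c(d)\nu$-porous at scale $2^{T-a-t+1}$, at all points coming from the dyadic cube of $y$. Again only $O_\nu(1)$ scales are lost. So the second hypothesis holds with $\theta/4$ in place of $\theta$. For $W$ large we conclude that $N_{a,b}(X',Y')\le C_1\eta$.

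Applying Lemma \ref{scales} and summing over the pieces gives
$$N_{0,T}(X,Y)\le4^{T/W}C_0^{T/W+1}(C_1\eta)^{\theta T/(4W)}\le C_02^{-T/W}.$$
This proves \eqref{goal}. The exponents depend only on $M,K_1,K_2$. \qed

\subsection{Proof of Theorem \ref{main}}

We use the following result of Dyatlov and Zahl \cite[Theorem 3]{DZa}, which holds in every dimension. Define $\B_{1/h,\chi}$ on the sphere $S^d$ as above, using the chordal distance. Suppose that for some $\rho<1$ and $\beta_0>0$,
\begin{equation}\label{dz}
\|1_{\Lambda(Ah^\rho)}\B_{1/h,\chi}1_{\Lambda(Ah^\rho)}\|\le C_{A,\chi}h^{\beta_0}
\end{equation}
for all $A>0$ and all smooth $\chi$ supported off the diagonal. Then the first conclusion of Theorem \ref{main} holds for every $\beta\in(0,\beta_0)$.

By a partition of unity and stereographic projection, it suffices to check \eqref{dz} on bounded subsets of $\R^d$; the projection only multiplies the kernel by bounded functions of $x$ and of $y$. Let $K\ne SM$ be the compact set of unit vectors based within distance one of the convex core. Suppose $x$ is $O(h^\rho)$-close to $x_0\in\Lambda$. Join $x_0$ by a geodesic to a limit point at distance $\ge c$ from it. When $C'h^\rho\le2^{-t}\le1/C'$, the point $(x,2^{-t})$ is within distance one of this geodesic, and so $v(x,t)\in K$. Taking $\rho:=1-\alpha/2$ and $T:=\lfloor\log_2(1/h)\rfloor$, we find $x\in Z_K(T,\alpha)$ for small $h$. Thus Theorem \ref{fup} gives \eqref{dz}.

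For \eqref{lap} we may take $\la>0$. Consider $e^{-(z-\la)^2}\chi R(z)\chi$ on the rectangle $|\Re z-\la|\le\la/2$, $-\beta\le\Im z\le1/\log\la$. Its norm is $O(\la^{-1}\log\la)$ on the top side, by the spectral theorem. By \eqref{strip} the same holds on the vertical sides, and the norm is $O(\la^C)$ on the bottom side. The bottom side has harmonic measure $O(1/\log\la)$ as seen from $z=\la$. Since the logarithm of the norm is subharmonic, \eqref{lap} follows. \qed

\section{Induction on scales}\label{scales-sec}

The factorisation used here is the one behind the butterfly algorithm \cite{CDY}. For discrete Cantor sets, the corresponding submultiplicativity appears in \cite{DJ0}.

\subsection{Harmless factors}

Let $p(x)$ and $q(y)$ be measurable maps into fixed boxes in Euclidean spaces, and let $m(p,q)$ be smooth near their product. Expanding $m$ in a Fourier series, we see that multiplying a kernel by $m(p(x),q(y))$ increases its operator norm by a factor $O(\|m\|_{C^k})$, for some fixed $k$. The same holds for matrices. We apply this to
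$$D(x_1,x_2;y_1,y_2):=\Phi(x_1,y_1)-\Phi(x_2,y_1)-\Phi(x_1,y_2)+\Phi(x_2,y_2),$$
which is a bilinear form in $x_1-x_2$ and $y_1-y_2$ with smooth coefficients. Suppose that $x_1,x_2$ are functions of $x$, that $y_1,y_2$ are functions of $y$, and that for some $t$,
$$|x_1-x_2|\le C2^{-t},\qquad|y_1-y_2|\le C2^{t-T}.$$
Take $p=(x_1,x_2,2^t(x_1-x_2))$ and $q=(y_1,y_2,2^{T-t}(y_1-y_2))$. We find that the factor $e^{\pm i\la D}$ changes norms by at most a constant depending on $d$. We call such factors \emph{harmless}.

\subsection{Proof of Lemma \ref{scales}}

The matrix $\partial_x\partial_y\Phi$ is a non-zero multiple of a reflection. So $\|\B\|\le C$ by H\"ormander's bound for non-degenerate oscillatory integrals \cite{Ho}, and $N_{a,b}\le C$ for every window. It therefore suffices to show that
\begin{equation}\label{submult}
N_{a,c}\le CN_{a,b}N_{b,c}\qquad(a\le b\le c).
\end{equation}

We first discretise. Let $x_0,y_0$ be the centres of the cubes $I,J$ in \eqref{Ndef}. Let $\bar x,\bar y$ be the centres of the dyadic cubes of sides $2^{-b}$, $2^{a-T}$ containing $x,y$. Up to a function of $x$ and a function of $y$,
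$$\Phi(x,y)=\Phi(\bar x,\bar y)+D(x,\bar x;y,y_0)+D(\bar x,x_0;y,\bar y),$$
and the last two terms give harmless factors. Hence $N_{a,b}$ is comparable to
$$2^{-d(b-a)/2}\sup_{I,J}\|E^{a,b}_{I,J}\|.$$
Here $E^{a,b}_{I,J}$ is the matrix $(e^{i\la\Phi(\bar x,\bar y)})$, indexed by the centres of the cubes making up $X_b\cap I$ and $Y_{T-a}\cap J$.

Now consider $E^{a,c}_{I,J}$, with row index $x$ and column index $y$. Let $x',y'$ be the centres of the dyadic cubes $I'\ni x$ and $J'\ni y$ of sides $2^{-b}$ and $2^{b-T}$. Up to the harmless factor $e^{i\la D(x,x';y,y')}$, the $(x,y)$ entry is
$$e^{i\la\Phi(x,y')}\,e^{-i\la\Phi(x',y')}\,e^{i\la\Phi(x',y)}.$$
This matrix is a composition of three maps. The first sends $f$ to
$$g(x',y'):=\sum_{y\in J'}e^{i\la\Phi(x',y)}f(y),$$
and is the direct sum over $J'$ of the matrices $E^{a,b}_{I,J'}$. The second multiplies $g$ by $e^{-i\la\Phi(x',y')}$, and is unitary. The third sends $g$ to $\sum_{y'}e^{i\la\Phi(x,y')}g(x',y')$, and is the direct sum over $I'$ of the matrices $E^{b,c}_{I',J}$. This proves \eqref{submult}. \qed

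\subsection{Proof of Lemma \ref{linear}}

We have $\kappa(x)=\nabla_y\Phi(x,y_0)$. By Taylor's formula, up to a function of $x$ and a function of $y$, the difference $\Phi(x,y)-\kappa(x)\cdot y$ is linear in $x-x_0$ and quadratic in $y-y_0$, with smooth coefficients. Since $\la2^{-a}2^{2(b-T)}\le2$, the resulting factor is a function of $(x,2^a(x-x_0))$ and $(y,2^{T-b}(y-y_0))$ with bounded derivatives, and may be removed. The claim follows on changing variables to $\kappa(x)$ and $\la y$. \qed

\section{Unique continuation}\label{uc-sec}

In this section we prove Proposition \ref{sparse}. We show that each scale at which $\supp\hat g$ is radially porous enlarges, by a definite amount, a ball on which $g$ is small. This is a multi-dimensional form of Beurling's gap theorem (see \cite{Ko}). The method, Gaussian smoothing followed by subharmonicity on complex lines, comes from the theory of Holmgren's theorem; compare \cite[Chapter VIII]{Ho1} and \cite{LL}.

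\begin{lemma}[One scale]\label{onescale}
For each $\nu\in(0,1)$ there are $c\in(0,1)$ and $\tau_0$ with the following property. Let $\tau\ge\tau_0$ and $\nu\le\rho\le4$. Suppose that $\|g\|\le1$, that $\|g\|_{L^2(B(0,\rho))}\le e^{-\tau}$, and that $\supp\hat g$ is radially $\nu$-porous at $0$ at scale $\tau$. Then
$$|e^{\Delta/2\tau}g|\le e^{-c\tau}\quad\hbox{on } B(0,\rho+c).$$
\end{lemma}

\begin{proof}
The function $G:=e^{\Delta/2\tau}g$ is entire, with
$$G(\zeta)=\Big(\frac\tau{2\pi}\Big)^{d/2}\int e^{-\tau(\zeta-z)^2/2}g(z)\,dz=(2\pi)^{-d/2}\int e^{i\zeta\cdot\xi-|\xi|^2/2\tau}\hat g(\xi)\,d\xi.$$
Apply Cauchy--Schwarz to each formula. For any $0\le\ell\le1$ we obtain
\begin{equation}\label{gauss}
|G(x+iy)|\le C\tau^{d/2}e^{\tau(|y|^2-\ell^2)/2},
\end{equation}
provided that either $B(x,\ell)\subset B(0,\rho)$, or $B(-\tau y,\tau\ell)$ misses $\supp\hat g$. The case $\ell=0$ always applies.

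Fix a unit vector $e$, and choose $|t_0|\le1$ so that $B(\tau t_0e,\nu\tau)$ misses $\supp\hat g$. For $w=s+it$ define the subharmonic function
$$u(w):=\frac1\tau\log\frac{|G((\rho-w)e)|}{C\tau^{d/2}}+\frac12\Re(w^2).$$
By \eqref{gauss} we have
\begin{gather*}
u\le s^2/2\ \hbox{ everywhere},\qquad u\le0\ \hbox{ for } 0\le s\le\nu,\\
u(it)\le-\nu^2/8\ \hbox{ for } |t-t_0|\le\nu/2.
\end{gather*}
Consider the harmonic measure of this last segment in the rectangle $0<s<\nu$, $|t|<2$. It is bounded below at the points $\nu/2+it$, $|t|\le1$, uniformly in $t_0$. By Harnack's inequality in the discs of radius $\nu/2$ about these points, we deduce that
$$u(s+it)\le-c_1s\qquad\hbox{for } 0\le s\le\nu/2,\ |t|\le1,$$
with $c_1=c_1(\nu)>0$. For $\eps\le\nu/4$ and real $|s|\le\eps/2$, averaging over the disc of radius $\eps$ about $s$ now gives $u(s)\le-c_2\eps+2\eps^2$. Fix $\eps=\eps(\nu)$ so that this is negative. As $e$ is arbitrary, $G$ is exponentially small on the shell $\bigl||x|-\rho\bigr|\le\eps/2$. Inside the shell, use \eqref{gauss} with $y=0$ and $\ell=\eps/2$.
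\end{proof}

\begin{lemma}[Many scales]\label{manyscales}
For $\nu,\delta\in(0,1)$ there is an integer $n$ with the following property. If $g\in H^2(\R^d)$ and $\supp\hat g$ is radially $\nu$-porous at $0$ at $n$ distinct dyadic scales in $[1,R]$, then
$$\|g\|_{L^2(B(0,2))}\le\delta\|g\|_{H^2}+e^R\|g\|_{L^2(B(0,\nu))}.$$
\end{lemma}

\begin{proof}
Take $c$ from Lemma \ref{onescale}, let $k:=\lceil2/c\rceil$, and let $\tau_*$ be large in terms of $\nu$ and $\delta$. If $n$ is large, we can select porous scales $\tau_1>\dots>\tau_k\ge\tau_*$ with $\tau_{i+1}\le c\tau_i/2$. Normalise so that $\|g\|+e^R\|g\|_{L^2(B(0,\nu))}=1$. Put $g_0:=g$ and $g_i:=e^{\Delta/2\tau_i}g_{i-1}$. These functions have the same Fourier support, and norm at most one. By Lemma \ref{onescale} and induction,
$$\|g_i\|_{L^2(B(0,\nu+ic))}\le e^{-c\tau_i/2}\qquad(1\le i\le k).$$
Also $\|g-g_k\|\le\sum_i(2\tau_i)^{-1}\|\Delta g\|\le\tau_*^{-1}\|\Delta g\|$. Hence $\|g\|_{L^2(B(0,2))}\le\tau_*^{-1}\|\Delta g\|+e^{-c\tau_*/2}$, and the claim follows.
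\end{proof}

Next we sum this estimate over phase space.

\begin{lemma}[Global form]\label{global}
For $\nu,\delta\in(0,1)$ there is an integer $n$ with the following property. Suppose that $Y$ is radially $\nu$-porous, at each point of a set $\Xi$, at $n$ dyadic scales in $[1,R]$, which may depend on the point. Suppose that the measurable set $\Omega$ contains a ball of radius $\nu$ inside every unit ball. Then whenever $\supp\hat f\subset Y(1)$,
$$\|\hat f\|_{L^2(\Xi(1))}\le\delta\|f\|+C(\nu,R)\|f\|_{L^2(\Omega)}.$$
\end{lemma}

\begin{proof}
Choose $1$-separated points $x_j$ such that $B(x_j,\nu)\subset\Omega$ and the balls $B(x_j,2)$ cover $\R^d$. Take a non-zero $\phi\in C_c^\infty(B(0,\nu/2))$, and a Schwartz function $\psi$ with $\supp\hat\psi\subset B(0,1)$ and $|\psi|\ge1$ on $B(0,2)$. Put $f_\xi:=(e^{-i\xi\cdot x}f)*\phi$.

Let $\xi\in\Xi(2)$. The function $\psi\,f_\xi(\cdot+x_j)$ has Fourier support in $Y(2)-\xi$. This set is radially $\nu/2$-porous at $0$ at $n-O_\nu(1)$ dyadic scales in $[1,R]$. Apply Lemma \ref{manyscales} with parameters $\nu/2$ and $\delta'$, square, and sum over $j$:
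$$\|f_\xi\|^2\le C\delta'^2\|f_\xi\|_{H^2}^2+Ce^{2R}\sum_j\|f_\xi\|^2_{L^2(B(x_j,\nu/2))}.$$
Integrate over $\xi\in\Xi(2)$, and use Plancherel's theorem. The left side is at least $c_\nu\|\hat f\|^2_{L^2(\Xi(1))}$. On the right we may integrate over all $\xi$, and we get at most $C_\nu\delta'^2\|f\|^2+C_\nu e^{2R}\|f\|^2_{L^2(\Omega)}$. It remains to take $\delta'$ small.
\end{proof}

\subsection{Proof of Proposition \ref{sparse}}

Let $\delta:=\theta\eta/6$, take $n$ from Lemma \ref{global} for $\nu/2$ and $\delta$, and put $W_1:=\lceil4n/\theta\rceil$. For $0\le k\le W$, let $\Xi_k$ be the set of $\xi\in Y$ having at least $n$ porous scales $2^j$ with $k\le j<k+W_1$. Counting the pairs $(k,j)$ shows that each $\xi\in Y$ lies in $\Xi_k$ for at least
$$\theta W-W_1-\theta(W+1)/4\ge\theta(W+1)/2$$
values of $k$.

Let $A$ be a large integer. Choose smooth functions $p_k,q_k,\gamma_k$ with values in $[0,1]$, equal to one on $X$, $Y$, $\Xi_k$ and supported in $X(2^{A-k})$, $Y(2^k)$, $\Xi_k(2^k)$ respectively, with the natural bounds on their derivatives. By the semiclassical calculus with parameter $2^{-A}$, the commutators of $p_k$ with $q_k(D)$ and $\gamma_k(D)$ have norm $O(2^{-A})$. Put
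$$\Omega_k:=\{x:\dist(x,X)\ge\nu2^{-k-1}\},\qquad S_k:=\Omega_k\cap X(2^{A-k}).$$
Then $\Omega_k$ contains a ball of radius $\nu2^{-k-1}$ inside every ball of radius $2^{-k}$. No point lies in more than $A+C_\nu$ of the sets $S_k$.

Let $\|f\|=1$, with $\hat f$ vanishing outside $Y$. Then $f_k:=q_k(D)(p_kf)$ equals $p_kf+O(2^{-A})$. We apply Lemma \ref{global}, rescaled by $2^k$ and with $R=2^{W_1}$, to $f_k$:
\begin{align*}
\|\gamma_k(D)f\|_{L^2(X)}\le\|p_k\gamma_k(D)f\|&\le\|\gamma_k(D)f_k\|+C2^{-A}\\
&\le\delta+C'2^{-A}+C'\|f\|_{L^2(S_k)}.
\end{align*}
Here $C'$ is independent of $A$ and $W$. Let $\gamma$ be the average of $\gamma_0,\dots,\gamma_W$. By Cauchy--Schwarz,
$$\|\gamma(D)f\|_{L^2(X)}\le\delta+C'2^{-A}+C'\Big(\frac{A+C_\nu}{W+1}\Big)^{1/2}\le3\delta,$$
if we take first $A$ and then $W$ large. Since $\gamma\ge\theta/2$ on $Y$, we may apply this bound to $\gamma(D)^{-1}f$. This gives $\|f\|_{L^2(X)}\le6\delta/\theta=\eta$. \qed

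\section{Unipotent flows and spheres}\label{unip-sec}

In this section we prove Proposition \ref{holes}. The methods are standard in homogeneous dynamics. Related classifications of geodesic planes are in \cite{MMO}, \cite{LO}, and Ratner's theory was brought to bear on semiclassical measures in \cite{ADM}, \cite{KM}.

Let $G$ be the group of orientation-preserving isometries of $\Hyp^{d+1}$. Passing to a double cover, we may assume $\Gamma\subset G$. The group $\Gamma$ has no torsion and no parabolic elements. Let $U=\{u_s\}$ be the group of translations by $se_1$, and let $a_t$ be the dilation by $2^{-t}$. For $g\in G$, let $v_g(x,t)\in SM$ be the projection of the image under $g$ of the downward unit vector at $(x,2^{-t})$. Put
$$\hat K:=\{\Gamma g:v_g(0,0)\in K\},$$
a compact proper subset of $\Gamma\backslash G$. Then $v_g(se_1,t)\in K$ if and only if $\Gamma gu_sa_t\in\hat K$.

We use Ratner's measure classification \cite{Ra} in the following form, due to Mozes and Shah \cite[Theorem 1.1]{MS}. It holds for any discrete subgroup $\Gamma$.

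\begin{theorem}[Ratner, Mozes--Shah]\label{ms}
Let $\mu_i$ be ergodic $U$-invariant probability measures on $\Gamma\backslash G$ converging weakly to a probability measure $\mu$. Let $H\subset G$ be the stabiliser of $\mu$, and let $z\in\supp\mu$. Then $\supp\mu=zH$. Moreover there are $g_i\to1$ such that, for all large $i$,
$$zg_i\in\supp\mu_i\subset zHg_i,\qquad g_iUg_i^{-1}\subset H.$$
\end{theorem}

Call a totally geodesic subspace $P\subset\Hyp^{d+1}$ \emph{periodic} if $2\le\dim P\le d$ and its stabiliser in $\Gamma$ acts cocompactly on it. Put
$$\mathcal N(P):=\{\Gamma g:\ gUg^{-1}\hbox{ preserves }P\}.$$

\begin{lemma}[Finiteness]\label{finite}
There are finitely many periodic subspaces $P_j$ such that every $U$-invariant probability measure supported in $\hat K$ is carried by $\bigcup_j\mathcal N(P_j)$.
\end{lemma}

\begin{proof}
By ergodic decomposition it suffices to treat ergodic measures. Let $\mu$ be in the weak closure of the set of those supported in $\hat K$. Take $H$ and $z=\Gamma g$ as in Theorem \ref{ms}. Let $H^0$ be the identity component of $H$, and put $H':=gH^0g^{-1}\supset gUg^{-1}$. The orbit $zH^0$ is compact, so $\Gamma\cap H'$ is cocompact in $H'$.

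We claim that $H'$ fixes no point of $\overline{\Hyp^{d+1}}$. The only candidate is $g\infty$. If this were fixed, $\Gamma\cap H'$ would be trivial or generated by a loxodromic element. Each orbit of $H'$ would then stay within bounded distance of a geodesic. This is absurd, as these orbits contain horocycles.

A connected Lie subgroup of $G$ with no fixed point in $\overline{\Hyp^{d+1}}$ preserves a totally geodesic subspace $P$ of dimension at least two, on which it induces all orientation-preserving isometries \cite[Section 4.4]{CG}. Take this $P$ for $H'$. It is proper, since $\hat K\ne\Gamma\backslash G$. Hence it is periodic.

Now let $\mu_i\to\mu$ be ergodic. Since $\supp\mu_i$ is connected, for large $i$ its points have the form $\Gamma g'$ with $g'\in gH^0g_i$. Then $g'Ug'^{-1}\subset H'$, so $\supp\mu_i\subset\mathcal N(P)$. Thus all ergodic measures in some neighbourhood of $\mu$ are carried by $\mathcal N(P)$. The lemma follows by weak compactness.
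\end{proof}

Let $\Sph$ consist of the boundaries of the subspaces $\gamma P_j$, $\gamma\in\Gamma$. As the $P_j$ are periodic, a hyperbolic ball of fixed radius meets only boundedly many of these subspaces. If $\dist(x,\Sigma)\le r\le\rad\Sigma$, then $(x,r)$ is within bounded hyperbolic distance of the subspace with boundary $\Sigma$. This proves \eqref{locfin}.

The next lemma is an elementary case of the linearisation method of Dani and Margulis \cite{DM}.

\begin{lemma}[Trapped segments lie on spheres]\label{segment}
Let $g\in G$, and let $\sigma\subset\R^d$ be a compact segment of positive length. If $v_g(x,t)\in K$ for all $x\in\sigma$ and all integers $t\ge0$, then $\sigma$ lies in a sphere of $g^{-1}\Sph$.
\end{lemma}

\begin{proof}
We may assume $\sigma\subset\R e_1$. Let $\mu_t$ be the distribution of $\Gamma gu_sa_t$, with $se_1$ uniform in $\sigma$. These measures are supported in $\hat K$. Since $u_sa_tu_{s'}=u_{s+2^{-t}s'}a_t$, some subsequence converges to a $U$-invariant probability measure $\mu$.

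If $g'Ug'^{-1}$ preserves $P$, then $g'^{-1}\partial P$ is an affine subspace. So by Lemma \ref{finite} there is $A$ such that, for every $A'$, the open set
$$\{\Gamma g':\ \hbox{some }\Sigma\in g'^{-1}\Sph\hbox{ has }\dist(0,\Sigma)<A,\ \rad\Sigma>A'\}$$
has $\mu$-measure greater than $1/2$. The same is then true for $\mu_t$, for large $t$ in the subsequence. Write $r:=A'2^{-t}$ and $\eps:=A/A'$. We have shown that
\begin{equation}\label{half}
\sum_\Sigma|\sigma\cap\Sigma(\eps r)|\ge|\sigma|/2,
\end{equation}
where the sum is over $\Sigma\in g^{-1}\Sph$ of radius at least $r$, and $|\cdot|$ denotes length.

If $\Sigma$ has centre $z_0$, radius $R\ge r$ and affine span $V$, then on $\Sigma(r)$ the function $\dist(z,\Sigma)^2$ is comparable to the quartic polynomial
$$\dist(z,V)^2+(|z-z_0|^2-R^2)^2/R^2.$$
For affine $\Sigma$ we omit the second term. Suppose $\sigma\not\subset\Sigma(r)$. Then each component of $\sigma\cap\Sigma(r)$ has a point at distance exactly $r$ from $\Sigma$, so the Remez inequality gives
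$$|\sigma\cap\Sigma(\eps r)|\le C\eps^{1/2}|\sigma\cap\Sigma(r)|.$$
If this held for every $\Sigma$ in \eqref{half}, then \eqref{locfin} would give $1/2\le Cn_0\eps^{1/2}$. Fix $A'$ so large that this is false. Then there are $r_k\to0$ and $\Sigma_k\in g^{-1}\Sph$ with $\sigma\subset\Sigma_k(r_k)$. Eventually $\rad\Sigma_k\ge|\sigma|/4$, so by \eqref{locfin} some sphere occurs infinitely often. This sphere contains $\sigma$.
\end{proof}

\subsection{Proof of Proposition \ref{holes}}

It remains to prove part (2). Suppose that its last assertion fails for $\nu=1/n$ and $t_1=n$, for every $n$. Composing the coordinates with a similarity, we may assume that it fails at $x=0$, $t=0$, $e=e_1$, in coordinates given by some $g_n\in G$. Since $\Gamma g_n\in\hat K$, we may assume $g_n\to g$. Each point of $[-1,1]e_1$ is within $1/n$ of a point $z$ with $v_{g_n}(z,t)\in K$ for $0\le t\le n$. As $K$ is closed, Lemma \ref{segment} applies to this segment and $g$. So for some $\Sigma\in\Sph$, the sphere $g^{-1}\Sigma$ contains the line $\R e_1$. But then $\dist(0,g_n^{-1}\Sigma)\to0$ and $\rad(g_n^{-1}\Sigma)\to\infty$. Thus \eqref{near} holds for large $n$, a contradiction.

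If the first assertion failed, the same argument would show that every segment in $B(0,1/2)$ lies in a sphere of $g^{-1}\Sph$. This is impossible, since these countably many spheres have measure zero. \qed

\section{The curvature estimate}\label{curv-sec}

In this section we prove Proposition \ref{curv}. We may assume that $T$ is large.

\subsection{Heuristics}

If $\hat f$ is supported in a slab of width $w$, then $f$ is roughly constant on segments of length $1/w$ normal to the slab. Such an $f$ can concentrate near a hyperplane containing the normal, but not near a sphere of radius $1/w$. A visit which does not begin at time zero begins at the scale of the radius of its sphere, and at later times the sphere looks flat. So we look for windows near the beginning of a visit of one variable, and deep inside a visit of the other.

\subsection{Step 1: the gain from one window}

Every sphere lies in a hypersphere, or hyperplane, of the same radius. In this step all spheres have dimension $d-1$.

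Let $[a,b]$ be a window of length $\ell\le T-b$, and let $I,J$ be as in \eqref{Ndef}. Suppose that
\begin{equation}\label{config}
X\cap I\subset\Sigma(2^{-b}),\qquad\emptyset\ne Y\cap J\subset\Sigma'(2^{a-T}),\qquad\rad\Sigma'\ge2^{\ell+b-T}.
\end{equation}
Choose $y_0\in\Sigma'$ within $2^{a-T}$ of $J$. Let $e$ be the unit normal to $\Sigma'$ at $y_0$, and let $\kappa$ be as in Lemma \ref{linear}. On $Y_{T-a}\cap J$ we have
$$|(y-y_0)\cdot e|\le C2^{a-T}+C2^{2(b-T)}/\rad\Sigma'\le C2^{a-T}.$$
So $\la(Y_{T-a}\cap J)$ lies in a slab with normal $e$ and width $C2^a$. Also $\kappa(X_b\cap I)$ lies within $C2^{-b}$ of $\kappa(\Sigma)$. Suppose that each line parallel to $e$ meets this neighbourhood in a set of length at most $m$. By Lemma \ref{linear}, the Hilbert--Schmidt bound in the direction $e$, and Plancherel's theorem in the other directions,
$$\|1_{X_b\cap I}\B1_{Y_{T-a}\cap J}\|\le C(2^am)^{1/2}.$$
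We use this in two cases.

If $\rad\kappa(\Sigma)\le C2^{k-a}$ with $k\ge0$, then we may take $m=C(2^{k-a}2^{-b})^{1/2}$. Thus
\begin{equation}\label{curved}
\|1_{X_b\cap I}\B1_{Y_{T-a}\cap J}\|\le C2^{-(\ell-k)/4}.
\end{equation}

If $\Sigma=\Sigma'$, then $\kappa(\Sigma)$ is a hyperplane with normal $e$, and we may take $m=C2^{-b}$. Thus
\begin{equation}\label{parallel}
\|1_{X_b\cap I}\B1_{Y_{T-a}\cap J}\|\le C2^{-\ell/2}.
\end{equation}

\subsection{Step 2: itineraries}

Let $x$ be $L$-spherical. Among its visits of length at least $L$, choose a minimal subfamily with the same union. This covers almost every point at most twice, so it has at most $2T/L$ members. Order them by left endpoint, and cut each one off where the next begins. We obtain intervals with disjoint interiors and total length at least $0.999T$, which we call the \emph{itinerary} of $x$. To each such interval $[s,t]$ belongs a sphere $\Sigma\in\Sph$ with
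\begin{equation}\label{itin}
\dist(x,\Sigma)\le2^{-t},\qquad\rad\Sigma\ge2^{-s},\qquad\hbox{and}\quad\rad\Sigma<2^{1-s}\ \hbox{ if } s\ge1.
\end{equation}
Call the interval \emph{fresh} if $s\ge1$. Call the itinerary \emph{lazy} if its fresh intervals have total length less than $T/100$. There are at most $(CL)^{4T/L}$ itineraries.

\subsection{Step 3: the case of many fresh intervals}

Suppose that all points of $X$ have one itinerary, that all points of $Y$ have another, and that these are not both lazy. By symmetry we may assume that the itinerary of $X$ is not lazy. Reflect the itinerary of $Y$ by $t\mapsto T-t$.

An \emph{overlap} is an intersection $[p,q]$, of positive length, of an interval $[s,t]$ for $X$ with a reflected interval $[s',t']$ for $Y$. There are at most $4T/L$ overlaps. Call an overlap \emph{useful} if
$$s\ge1\ \hbox{ and }\ p-s\le\frac{q-p}4,\qquad\hbox{or}\qquad t'\le T-1\ \hbox{ and }\ t'-q\le\frac{q-p}4.$$

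We claim that each useful overlap contains a window with
\begin{equation}\label{useful}
N_{a,b}(X,Y)\le Cn_0^22^{-(q-p)/16}.
\end{equation}
The two alternatives are symmetric, so consider the first. Take $a:=p$ and $\ell:=b-a:=\lfloor(q-p)/2\rfloor$, and fix $I,J$. By \eqref{locfin}, the points of $X\cap I$ use only $O(n_0)$ spheres for the interval in question, and likewise for $Y\cap J$. Split these sets accordingly. Since $b\le t$, $s'\le a$ and $b+\ell\le t'$, each pair of pieces obeys \eqref{config}. By \eqref{itin}, $\Sigma$ has radius less than $2^{1-s}\le1$. So it lies in $Q(3)$, and $\rad\kappa(\Sigma)\le C2^{-s}$. Now \eqref{useful} follows from \eqref{curved} with $k=p-s$.

Next we bound the total length of the useful overlaps from below. Call the part of $[0,T]$ not covered by the reflected intervals the \emph{gap}. Let $[s,t]$ be a fresh interval for $X$. Its overlap with $[s',t']$ is useful if $s'\le s$, and also if $t'<t$. So at most one of its overlaps is not useful. Such an overlap has the form $[s',t]$ with $s'-s>(t-s')/4$, so that $s'-s>(t-s)/5$. In all cases, at least one fifth of $[s,t]$ is covered by useful overlaps and the gap. Summing, the useful overlaps have total length at least
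$$\frac15\cdot\frac T{100}-\frac T{1000}=\frac T{1000}.$$

By \eqref{useful} and Lemma \ref{scales}, $N_{0,T}(X,Y)\le C(Cn_0^2)^{4T/L}2^{-T/16000}$. The sum over all pairs of itineraries that are not both lazy is therefore at most
$$C(CL)^{8T/L}(Cn_0^2)^{4T/L}2^{-T/16000}\le C2^{-T/20000},$$
provided $L$ is large in terms of $d$ and $n_0$.

\subsection{Step 4: the lazy case}

It remains to treat sets $X,Y$ all of whose points have lazy itineraries. Each such point has a visit containing $[0,0.989T]$. Put $a:=\lceil T/50\rceil$. By \eqref{locfin}, after splitting each set into $O(n_0)$ pieces we may assume that
$$X\subset\Sigma(2^{a-T}),\qquad Y\subset\Sigma'(2^{a-T}),$$
where $\Sigma,\Sigma'$ are hyperspheres or hyperplanes of radius at least one. Write $Y=Y'\cup Y''$, where $Y':=Y\cap\Sigma(2^{-5a})$ and $Y'':=Y\setminus Y'$.

For $Y''$, use the window $[a,a+\lfloor T/3\rfloor]$. Then \eqref{config} holds, and $\dist(y_0,\Sigma)\ge2^{-5a-1}$. Hence $\kappa(\Sigma)$ lies in a ball of radius $2^{5a+2}$. By \eqref{curved} with $k=6a$, and Lemma \ref{scales},
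$$N_{0,T}(X,Y'')\le C2^{-(T/3-6a)/4}\le C2^{-T/20}.$$

For $Y'$, exchange the two variables and use the window $[a,5a]$. Then \eqref{config} holds with both spheres equal to $\Sigma$. By \eqref{parallel} and Lemma \ref{scales},
$$N_{0,T}(X,Y')\le C2^{-2a}\le C2^{-T/25}.$$
This proves Proposition \ref{curv}, and completes the proofs of Theorems \ref{main} and \ref{fup}. \qed

\section{Applications}\label{app-sec}

\subsection{Proof of Proposition \ref{conic}}

For bounded $\la$, \eqref{conic-lap} is the case $V=0$ of the quantitative limiting absorption principle of \cite{RT} and its low energy refinement. So let $\la$ be large. Write $R'_\pm$ for the two resolvents in \eqref{conic-lap}, and put $\|f\|_+:=\|r^sf\|$ and $\|u\|_-:=\|r^{-s}u\|$. We glue, in the spirit of \cite{Da}, using two known estimates.
\begin{itemize}
\item (Cardoso--Vodev \cite{CV}) If $E:=\{r\ge r_0\}$ with $r_0$ large, then $\|1_ER'_\pm1_Ef\|_-\le C\la^{-1}\|f\|_+$.
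\item (Datchev--Vasy \cite{DV1}, \cite{DV2}) On the convex cocompact manifold $M$, the bound \eqref{lap} implies $\|\chi R(\la)\phi\|\le C\la^{-1}(\log\la)^{1/2}$ for $\chi,\phi\in C_c^\infty(M)$ with $\phi$ supported away from the convex core.
\end{itemize}

Let $u=R'_\pm f$. Let $\chi$ be a cutoff equal to one near the core, supported in the region common to $M$ and $M'$. Every geodesic through a point outside the core reaches the interior of $E$ in at least one time direction. So for $\phi\in C_c^\infty(M')$ supported away from the core, the elliptic and propagation estimates \cite[Appendix E]{DZw} give
$$\|\phi u\|+\la^{-1}\|\phi\nabla u\|\le C\|1_Eu\|_-+C\la^{-1}\|f\|_++C\la^{-1}\|u\|_-.$$
As $\chi u$ is compactly supported, we have on $M$
$$\chi u=R\big(\sqrt{\la^2-d^2/4}\big)(\chi f-[\Delta,\chi]u).$$
We estimate the first term by \eqref{lap} and the second by the Datchev--Vasy bound. After absorbing the error terms, this gives
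\begin{equation}\label{glue}
\|u\|_-\le C(\log\la)^{1/2}\big(\|1_Eu\|_-+\la^{-1}\|f\|_+\big)+C\la^{-1}\log\la\,\|\chi f\|.
\end{equation}
If $f$ is supported in $E$, then \eqref{glue} and the Cardoso--Vodev bound give $\|u\|_-\le C\la^{-1}(\log\la)^{1/2}\|f\|_+$. By duality, $\|1_Eu\|_-$ obeys this bound for every $f$. Inserting this into \eqref{glue} proves \eqref{conic-lap}.

The spectrum of $M'$ is absolutely continuous. By Stone's formula, \eqref{conic-lap} bounds the weighted spectral density at energy $\la^2$ by $Cm(\la)^{-2}$. The smoothing estimate follows from Plancherel's theorem in $t$, as in \cite{Ka}. \qed

\subsection{Proof of Theorem \ref{control}}

We follow the strategy of \cite{DJ}. It simplifies here, because Theorem \ref{fup} already allows a small proportion of exceptional times.

Let $\varphi^t$ be the homogeneous geodesic flow on $T^*M\setminus0$, and put $V(t):=e^{-it\sqrt{-\Delta_M}}$. Fix $\rho<1$. Let $S_+$ be the class of compactly supported symbols for which derivatives along the weak stable foliation cost $O(1)$, and other derivatives cost $O(h^{-\rho})$. Define $S_-$ in the same way with the weak unstable foliation. We need the following facts from \cite[Sections 3 and 4]{DZa}, which are proved there in all dimensions; see also \cite[Section 5 and Appendix]{DJ}.
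\begin{itemize}
\item[(a)] There are quantisations $\Op^\pm$ of $S_\pm$ which are uniformly bounded on $L^2$. Up to errors $O(h^c)$, $c>0$, they are multiplicative and agree with $\Op_h$ on symbols independent of $h$.
\item[(b)] Let $b\in C_c^\infty(T^*M\setminus0)$. Uniformly for $0\le t\le\tau:=\rho\log(1/h)$, the symbol $b\circ\varphi^{\pm t}$ is bounded in $S_\pm$, and iterating Egorov's theorem gives
$$V(\mp t)\Op_h(b)V(\pm t)=\Op^\pm(b\circ\varphi^{\pm t})+o(1).$$
\item[(c)] Let $b$ be supported in a sufficiently small open set $O\subset\{1/2<|\xi|<2\}$. Lift $O$ to $T^*\Hyp^{d+1}$, and choose half-space coordinates in which the endpoints of its geodesics are bounded. For $a_\pm\in S_\pm$, let $X_+$ be the set of forward endpoints of $O\cap\supp a_+$, and $X_-$ the set of backward endpoints of $O\cap\supp a_-$. Then for some fixed $\chi$,
$$\|\Op^+(a_+)\Op_h(b)\Op^-(a_-)\|\le C\sup_{1/2\le w\le2}\|1_{X_+}\B_{w/h,\chi}1_{X_-}\|+o(1).$$
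\end{itemize}
Statement (c) is the reduction carried out in \cite[Section 4.4]{DZa}. Each foliation is made vertical by a symplectic map whose base variables are $w=|\xi|$ and the relevant endpoint. The transition between the two maps is quantised by $\B_{w/h,\chi}$, acting for each fixed $w$.

Suppose now that the theorem fails. Then along a sequence $h\to0$ there are $u$ with $\|u\|=1$, $\Op_h(a)u=o(1)$ and $(-h^2\Delta_M-1)u=o(h/\log(1/h))$. By the spectral theorem,
\begin{equation}\label{stationary}
V(t)u=e^{-it/h}u+o(1)\quad\hbox{uniformly for } |t|\le\log(1/h).
\end{equation}
Choose a smooth $q:S^*M\to[0,1]$ with maximum one, supported where $a\ne0$, and extend it homogeneously of degree zero. Let $\psi=\psi(|\xi|)$ be a cutoff equal to one near $S^*M$, supported so close to $S^*M$ that $a\ne0$ on $\supp\psi q$. By ellipticity, $\Op_h(\psi q)u=o(1)$ and $\Op_h(\psi^2)u=u+o(1)$.

Identify $S^*M$ with $SM$. Let $K_1:=\{q\le1/2\}$, and let $K_2$ be its image under reversal of direction. Take $\alpha<1$ from Theorem \ref{fup}, and put $\rho:=1-\alpha/3$ and
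$$q_\pm:=\frac1\tau\int_0^\tau q\circ\varphi^{\pm t}\,dt.$$
By (b) and \eqref{stationary}, $\Op^\pm(\psi q_\pm)u=o(1)$. Let $\alpha'>0$ be small, take $F\in C_c^\infty((-\alpha',\alpha'))$ equal to one near zero, and put $a_\pm:=\psi^2F(q_\pm)\in S_\pm$. Then $\psi^2-a_\pm$ is the product of $\psi q_\pm$ and the symbol $\psi(1-F(q_\pm))/q_\pm\in S_\pm$. So by (a),
\begin{equation}\label{fixed}
\Op^+(a_+)\Op_h(\psi^2)\Op^-(a_-)u=u+o(1).
\end{equation}

Split $\psi^2$ into finitely many symbols $b$ as in (c), and let $T:=\lfloor\log_2(w/h)\rfloor$. If $x\in X_+$, then up to a bounded time shift the vertical geodesic to $x$ converges exponentially to an orbit along which $\int_0^\tau q\,dt\le\alpha'\tau$. Each integer $t\in[C,\rho T-C]$ with $v(x,t)\notin K_1$ contributes a fixed positive amount to this integral. Hence the number of integers $t\in[0,T]$ with $v(x,t)\notin K_1$ is at most
$$C\alpha'T+(1-\rho)T+C\le\alpha T,$$
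if $\alpha'$ and $h$ are small. So $X_+\subset Z_{K_1}(T,\alpha)$, and in the same way $X_-\subset Z_{K_2}(T,\alpha)$. By (c) and Theorem \ref{fup}, the operator in \eqref{fixed} has norm $o(1)$. This contradiction proves the estimate.

The statement on semiclassical measures follows at once. For the bound on $\Omega$, take $a$ supported over $\Omega$, and treat the finitely many remaining eigenspaces by unique continuation. \qed

\end{document}
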